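\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\real}{Re}
\newcommand{\Pset}{\mathcal{P}}
\newcommand{\Sset}{\mathcal{S}}
\newcommand{\ind}{\mathbf{1}}

\title{Rotating Vortex Patches with Any Number of Corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show that for every \(m \geq 1\) the two-dimensional Euler
  equation has a uniformly rotating vortex patch with exactly \(m\)
  corners, all right angles, and we determine its shape near the
  corners. For \(m \geq 2\), which includes the triangular case
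  \(m = 3\), the patch terminates a connected family issuing from the
  disc. The proof rests on a fixed point problem with a prescribed
  stagnation point and on a positivity property of the logarithmic
  potential.
\end{abstract}

\section{Introduction}
\label{sec:introduction}
The incompressible Euler equation in the plane, written for the
vorticity \(\omega\), is
\begin{equation}
  \label{eq:euler}
  \omega_{t} + \nabla^{\perp}\psi \cdot \nabla\omega = 0,\quad
  \psi = \frac{1}{2\pi}\log|\cdot| * \omega.
\end{equation}
A vortex patch is a weak solution for which \(\omega\) is the
characteristic function of a bounded set. We identify
\(\mathbb{R}^{2}\) with \(\mathbb{C}\), write
\(z = x + iy = re^{i\theta}\) and let
\begin{equation*}
  \psi_{D}(z) = \frac{1}{2\pi}\int_{D}\log|z - w|\ dw,
\end{equation*}
where \(dw\) is area measure. This function belongs to
\(C^{1}(\mathbb{C})\). A Jordan domain \(D\) with piecewise \(C^{1}\)
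boundary gives a solution of \eqref{eq:euler} that rotates rigidly
about \(z_{0}\), with angular velocity \(\Omega\), when for some
constant \(C\)
\begin{equation}
  \label{eq:vstate}
  \Psi := \psi_{D} - \frac{\Omega}{2}|z - z_{0}|^{2} - C = 0
  \quad\text{on } \partial D.
\end{equation}
Such a domain is called a V-state, and the zeros of \(\nabla\Psi\) are
its stagnation points.

The classical examples are the disc and Kirchhoff's ellipses. Deem and
Zabusky found V-states with \(m\)-fold symmetry numerically
\cite{DeemZabusky}, and Burbea showed that they bifurcate from the disc
at \(\Omega = \frac{m - 1}{2m}\) \cite{Burbea}. The boundary regularity
along these local branches was established in \cite{HMV, CCG}. Further
local branches bifurcate from the ellipses \cite{CCG, HmidiMateu}.
Restrictions on \(\Omega\) are proved in \cite{GPSY, Park}.

Wu, Overman and Zabusky followed the branches with \(m \geq 3\)
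numerically and found that they end in patches with \(m\) corners
\cite{WOZ}. Overman's local analysis indicated that the corners are
right angles \cite{Overman}. Computations of the branches that leave
the ellipses also show limiting patches, among them one with a single
corner and one with two \cite{Kamm, LFW}. The existence of these
limiting V-states is the counterpart for vortex patches of the
existence of the highest water wave.

Hassainia, Masmoudi and Wheeler continued Burbea's branches globally
\cite{HMW}. They proved that the angular velocity of the fluid in the
rotating frame becomes arbitrarily small somewhere on the boundary, and
conjectured that patches with right-angled corners exist as limits
along the branches. Wang, Zhang and Zhou studied the form that a
singular boundary point must have \cite{WZZ}. The closest result to
ours is the recent theorem of Huang, Tong and Zheng, who constructed
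\(m\)-fold V-states with right-angled corners for \(m \geq 12\)
\cite{HTZ}.

Here we construct V-states with any number of corners. This includes
the limiting triangle \(m = 3\), as well as the cases \(m = 1\) and
\(m = 2\), which are not reached by following a primary branch from the
disc. Throughout the paper \(m_{1} = \max(m, 2)\).
\begin{theorem}
  \label{thm:main}
  For every \(m \geq 1\) there is a V-state
  \(D = \{re^{i\theta} : 0 \leq r < R(\theta)\}\), with \(R\) positive,
  continuous, even and \(\frac{2\pi}{m}\)-periodic, which has the
  following properties.
  \begin{enumerate}
  \item \(R(0) = 1\), \(R\) is real analytic and less than \(1\) on
    \((0, \frac{2\pi}{m})\), and \(R'(\theta) \to \mp 1\) as
    \(\theta \to 0^{\pm}\). Thus \(\partial D\) has exactly \(m\)
    corners, and they are right angles.
  \item As \(\theta \to 0\),
    \begin{equation}
      \label{eq:asymptotics}
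      R(\theta) = 1 - |\theta|
      - \frac{\pi(3 - 8\Omega)}{4}\frac{|\theta|}{\log(1 / |\theta|)}
      + o\left(\frac{|\theta|}{\log(1 / |\theta|)}\right).
    \end{equation}
  \item All Fourier coefficients of \(R\) are nonnegative, and
    \begin{equation*}
      \frac{1}{2} - \frac{1}{m_{1}} < \Omega < \frac{1}{2} - \frac{1}{2m_{1}}.
    \end{equation*}
  \end{enumerate}
  The centre of rotation lies on the real axis, and is the origin if
  \(m \geq 2\).
\end{theorem}
The second result joins the singular patch to Burbea's bifurcation
point. We normalise V-states by \(R(0) = 1\) and measure how close the
tip \(z = 1\) is to stagnation by
\begin{equation}
  \label{eq:kappa}
  \kappa = 1 - \frac{2\Psi_{x}(1)}{1 - 2\Omega}.
\end{equation}
\begin{theorem}
  \label{thm:branch}
  For every \(m \geq 2\) there is a compact connected set
  \(\mathcal{C}_{m} \subset \mathbb{R} \times C(\mathbb{T})\) of
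  V-states \((\Omega, R)\), with \(R\) even and
  \(\frac{2\pi}{m}\)-periodic, which \(\kappa\) maps onto \([0, 1]\).
  \begin{enumerate}
  \item The only element with \(\kappa = 0\) is the disc
    \((\frac{m - 1}{2m}, 1)\).
  \item If \(0 < \kappa < 1\), then \(R\) is \(C^{1}\), \(R' < 0\) on
    \((0, \frac{\pi}{m})\), there is no stagnation point on
    \(\partial D\), and part 3 of Theorem \ref{thm:main} holds.
  \item If \(\kappa = 1\), then all conclusions of Theorem
    \ref{thm:main} hold, \(R\) is strictly decreasing on
    \([0, \frac{\pi}{m}]\), and \((\Omega, R)\) is a limit of elements
    with \(\kappa < 1\).
  \end{enumerate}
\end{theorem}
\begin{remark}
  We do not prove that the singular patches are unique, that
  \(\mathcal{C}_{m}\) is a curve, or that it coincides with the closure
  of the particular curve constructed in \cite{HMW}.
\end{remark}

Our starting point is the construction by Dahne and G\'omez-Serrano of
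a highest cusped wave for the Burgers-Hilbert equation \cite{DGS}, an
equation that was introduced as a model for the boundary of a vortex
patch \cite{MarsdenWeinstein, BielloHunter}. They place a stagnation
point at the crest from the outset. This removes the wave speed and
replaces the logarithmic kernel by one from which the value at the
crest has been subtracted, and the singular wave is then found as a
fixed point. We apply this idea to the full contour problem.
Prescribing the stagnation point eliminates both \(C\) and \(\Omega\)
from \eqref{eq:vstate}, and the subtracted kernel gives the shape of
the corner. Fixed point problems with a prescribed corner are also used
in \cite{HTZ} and, for a touching pair of translating patches, in
\cite{HuangTong}.

The main difficulty is to control the fixed point map. In \cite{DGS}
this is done with an accurate approximate solution and a
computer-assisted contraction estimate. For small \(m\) the limiting
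patch is far from a disc, and one has to prevent the boundary from
overhanging, from touching itself, and from collapsing onto a union of
segments. Collapse does occur along the ellipses. We replace the
contraction estimate by an algebraic fact. Suppose that \(D\) is
bounded by the curve
\begin{equation}
  \label{eq:curve}
  r^{2} = b + \sum_{j \geq 2}c_{j}r^{j}\cos(j\theta),\quad c_{j} \geq 0,
\end{equation}
and that inside \(D\)
\begin{equation*}
  4\psi_{D} = \text{constant} + r^{2} - \sum_{k \geq 1}\Phi_{k}r^{k}\cos(k\theta).
\end{equation*}
We show that each \(\Phi_{k}\) is an explicit power series in \(b\) and
the \(c_{j}\) with nonnegative coefficients, see Proposition
\ref{prop:positivity}. V-states are then eigenvectors of a map that
preserves a cone, and for curves in this cone a stagnation point can
first appear only at the tips. Cones of functions with positive Fourier
coefficients have been used for dispersive waves, for instance in
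\cite{BBB}, but we have not seen this property of the logarithmic
potential before. No computer calculation is needed.

Section \ref{sec:reduction} turns \eqref{eq:vstate} into a fixed point
problem. Section \ref{sec:lagrange} proves the positivity property, and
Section \ref{sec:bounds} derives bounds from it. The solutions are
constructed in Section \ref{sec:construction}. Their corners are
studied in Section \ref{sec:corner} and their monotonicity in Section
\ref{sec:monotonicity}. Section \ref{sec:proof} completes the proofs of
the two theorems. Appendix \ref{sec:integral} evaluates the integral
that gives the constant in \eqref{eq:asymptotics}.

\section{Reduction to a fixed point problem}
\label{sec:reduction}
Inside a V-state \(\Delta\Psi = 1 - 2\Omega\), so \(\Psi\) is a
multiple of \(r^{2}\) plus a harmonic function. We take the Taylor
coefficients of this harmonic function as unknowns. For a nonnegative
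sequence \(c = (c_{j})_{j \geq 2}\) let
\begin{equation*}
  \|c\| = \sum_{j \geq 2}jc_{j},\quad b = 1 - \sum_{j \geq 2}c_{j},
\end{equation*}
and define
\begin{equation*}
  \Pset = \{c : c_{j} \geq 0,\ \|c\| \leq 2,\ c_{2} < 1\}.
\end{equation*}
We give \(\Pset\) the topology of \(\ell^{1}\), not that of
\(\|\cdot\|\). Since \(\sum_{j > N}c_{j} \leq 2 / N\), this is the
topology of coordinatewise convergence, and
\(\{c \in \Pset : c_{2} \leq t\}\) is compact and convex for each
\(t \in [0, 1)\). Note that \(b > 0\) on \(\Pset\).

For \(c \in \Pset\) and \(0 \leq r \leq 1\) set
\begin{equation*}
  p(r, \theta) = b + \sum_{j \geq 2}c_{j}r^{j}\cos(j\theta) - r^{2},\quad
  q(r, \theta) = 1 - \frac{1}{2}\sum_{j \geq 2}jc_{j}r^{j - 2}\cos(j\theta).
\end{equation*}
Then \(p\) is \(C^{1}\) on the closed unit disc and \(p_{r} = -2rq\).
The choice of \(b\) gives \(p(1, 0) = 0\), and \(\nabla p\) vanishes at
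this point precisely when \(\|c\| = 2\).
\begin{lemma}
  \label{lemma:domain}
  Let \(c \in \Pset\). Then \(q \geq 1 - \|c\| / 2\), and \(q > 0\) for
  \(r < 1\). For each \(\theta\) the equation \(p(r, \theta) = 0\) has
  exactly one root \(R(\theta) \in (0, 1]\). This root is even in
  \(\theta\), jointly continuous in \((c, \theta)\), and real analytic
  in \(\theta\) where it is less than \(1\). Moreover
  \(R(\theta) = 1\) if and only if \(\cos(j\theta) = 1\) for all \(j\)
  with \(c_{j} > 0\).
\end{lemma}
\begin{proof}
  We have \(q \geq 1 - \frac{1}{2}\sum jc_{j}r^{j - 2}\). For \(r < 1\)
  this is positive: it equals \(1 - c_{2}\) if \(c_{j} = 0\) for all
  \(j \geq 3\), and otherwise it exceeds \(1 - \|c\| / 2\). So \(p\) is
  strictly decreasing in \(r\), with
  \begin{equation*}
    p(0, \theta) = b > 0,\quad
    p(1, \theta) = -\sum_{j \geq 2}c_{j}(1 - \cos(j\theta)) \leq 0.
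  \end{equation*}
  This gives the root and the last statement. Continuity follows from
  the uniqueness of the root and the joint continuity of \(p\) in
  \((c, r, \theta)\). Analyticity follows from the implicit function
  theorem.
\end{proof}
We let \(D = D(c) = \{r < R(\theta)\}\), which is the set where
\(p > 0\), and we write \(q_{R}(\theta) = q(R(\theta), \theta)\).
\begin{remark}
  If \(c_{2} = 0\), then \(\sum c_{j} \leq \frac{2}{3}\) and the
  equation \(p = 0\) gives \(R^{2} \geq 1 - \frac{2}{3}(1 + R^{3})\),
  that is \(R \geq \frac{1}{2}\). Equality is attained for
  \(c_{3} = \frac{2}{3}\), where \(D\) is an equilateral triangle. In
  particular \(R \geq \frac{1}{2}\) for all the V-states with
  \(m \geq 3\) that we construct.
\end{remark}

The function \(\psi_{D} - r^{2} / 4\) is harmonic in \(D\) and even in
\(\theta\). We define \(\Phi_{k} = \Phi_{k}(c)\) by its expansion at
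the origin,
\begin{equation}
  \label{eq:interior}
  \psi_{D} = \psi_{D}(0) + \frac{1}{4}\Big(r^{2} - \sum_{k \geq 1}\Phi_{k}r^{k}\cos(k\theta)\Big).
\end{equation}
To compute the coefficients, remove a small disc centred at the origin
from \(D\). On the rest use
\(\log|z - w| = \log|w| - \sum_{k \geq 1}\frac{1}{k}\real (z / w)^{k}\)
and integrate in \(|w|\). This gives
\begin{equation}
  \label{eq:Phi}
  \Phi_{k} = \frac{1}{\pi k}\int_{0}^{2\pi}\frac{R(\theta)^{2\mu} - 1}{\mu}\cos(k\theta)\ d\theta,
  \quad \mu = 1 - \frac{k}{2}.
\end{equation}
Here and below \((Y^{\mu} - 1) / \mu\) means \(\log Y\) when
\(\mu = 0\). By Lemma \ref{lemma:domain} each \(\Phi_{k}\) is
continuous on \(\Pset\). We write \(\Phi(c) = (\Phi_{k})_{k \geq 2}\).
The coefficient \(\Phi_{1}\) is left out because it only determines the
centre of rotation.
\begin{proposition}
  \label{prop:reduction}
  Suppose that \(c \in \Pset\) and \(\Phi(c) = ac\) with
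  \(0 < a < 1\). Then \(D(c)\) satisfies \eqref{eq:vstate} with
  \begin{equation*}
    \Omega = \frac{1 - a}{2},\quad z_{0} = \frac{\Phi_{1}}{4\Omega},\quad
    \Psi = -\frac{a}{4}p \quad\text{in } \overline{D}.
  \end{equation*}
  On \(\partial D\) we have \(\Psi_{r} = \frac{a}{2}Rq_{R}\), and the
  number \eqref{eq:kappa} equals \(\|c\| / 2\).
\end{proposition}
\begin{proof}
  Near the origin \eqref{eq:interior} shows that
  \begin{equation*}
    \psi_{D} - \frac{1 - a}{4}r^{2} + \frac{\Phi_{1}}{4}x + \frac{a}{4}p
  \end{equation*}
  is constant. This function is harmonic in \(D\) and continuous on
  \(\overline{D}\), so it is constant there. Completing the square
  gives the formula for \(\Psi\). The remaining statements follow from
  \(p_{r} = -2rq\) and \(q(1, 0) = 1 - \|c\| / 2\).
\end{proof}
Prescribing \(\kappa\) therefore eliminates the angular velocity, and
we are left with the fixed point problem
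\begin{equation}
  \label{eq:fixed-point}
  c = 2\kappa\frac{\Phi(c)}{\|\Phi(c)\|}.
\end{equation}
A solution with \(\kappa = 1\) has a stagnation point at \(z = 1\). For
the right hand side to lie in \(\Pset\) we need, above all, that
\(\Phi_{k} \geq 0\).

\section{The Lagrange series}
\label{sec:lagrange}
We solve \eqref{eq:curve} by a power series. Let
\(\gamma_{j} = c_{j}b^{j / 2 - 1}\). In terms of \(Y = R^{2} / b\) and
\(\beta_{j} = \gamma_{j}\cos(j\theta)\) the equation \(p = 0\) reads
\begin{equation}
  \label{eq:Y}
  Y = 1 + g(Y),\quad g(Y) = \sum_{j \geq 2}\beta_{j}Y^{j / 2}.
\end{equation}
Regard the \(\beta_{j}\) for the moment as independent variables. Then
\eqref{eq:Y} has a unique formal power series solution \(Y = e^{Z}\)
such that \(Z\) has no constant term.
\begin{lemma}
  \label{lemma:convergence}
  The series \(Z\) has nonnegative coefficients and linear part
  \(\sum\beta_{j}\). For \(c \in \Pset\) it converges absolutely when
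  \(|\beta_{j}| \leq \gamma_{j}\) for all \(j\), and
  \(Z(\gamma) \leq \log(1 / b)\). At
  \(\beta_{j} = \gamma_{j}\cos(j\theta)\) we have
  \(be^{Z} = R(\theta)^{2}\).
\end{lemma}
\begin{proof}
  After division by \(Y\), equation \eqref{eq:Y} becomes
  \begin{equation}
    \label{eq:Z}
    Z = -\log\Big(1 - \sum_{j \geq 2}\beta_{j}e^{(j / 2 - 1)Z}\Big).
  \end{equation}
  Since \(j \geq 2\), the right hand side is a series in \(Z\) and the
  \(\beta_{j}\) with nonnegative coefficients. Iterate it, starting
  from \(Z_{0} = 0\). The iterates \(Z_{n}\) have nonnegative
  coefficients which increase with \(n\), and \(Z_{n}\) agrees with
  \(Z\) up to degree \(n\).

  Because \(\sum\gamma_{j}b^{1 - j / 2} = 1 - b\), the number
  \(\log(1 / b)\) solves \eqref{eq:Z} at \(\beta = \gamma\). By
  induction \(Z_{n}(\gamma) \leq \log(1 / b)\), and monotone
  convergence gives \(Z(\gamma) \leq \log(1 / b)\). All series in
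  \eqref{eq:Z} therefore converge absolutely for
  \(|\beta_{j}| \leq \gamma_{j}\), and \eqref{eq:Z} holds there as an
  identity between numbers. At \(\beta_{j} = \gamma_{j}\cos(j\theta)\)
  it says that \(r = (be^{Z})^{1 / 2} \in (0, 1]\) is a root of
  \(p(r, \theta)\). Hence \(r = R(\theta)\).
\end{proof}
A product of cosines has nonnegative Fourier coefficients. It follows
that so does \(R^{s} = b^{s / 2}e^{sZ / 2}\) for every \(s > 0\). This
does not settle the sign of \(\Phi_{k}\), since \eqref{eq:Phi} involves
negative powers of \(R\). For those we use the two classical forms of
Lagrange's inversion theorem (see e.g.\ \cite{Gessel}): if
\(Y = 1 + g(Y)\), then
\begin{equation*}
  F(Y) = F(1) + \sum_{N \geq 1}\frac{(F'g^{N})^{(N - 1)}(1)}{N!},\quad
  \frac{1}{1 - g'(Y)} = \sum_{N \geq 0}\frac{(g^{N})^{(N)}(1)}{N!}.
\end{equation*}
With \(J = (j_{1} + \dots + j_{N}) / 2\) they give
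\begin{align}
  \label{eq:lagrange-1}
  \frac{Y^{\mu} - 1}{\mu}
  &= \sum_{N \geq 1}\frac{1}{N}\sum_{j_{1}, \dots, j_{N} \geq 2}
    \binom{J + \mu - 1}{N - 1}\beta_{j_{1}}\cdots\beta_{j_{N}},\\
  \label{eq:lagrange-2}
  \frac{1}{1 - g'(Y)}
  &= \sum_{N \geq 0}\sum_{j_{1}, \dots, j_{N} \geq 2}
    \binom{J}{N}\beta_{j_{1}}\cdots\beta_{j_{N}}.
\end{align}
These are identities between formal series. Each coefficient involves
only finitely many of the variables, so the classical theorem applies.
The left hand side of \eqref{eq:lagrange-1} is an entire function of
\(Z\), so by Lemma \ref{lemma:convergence} this series converges
absolutely for \(|\beta_{j}| \leq \gamma_{j}\).

For \(\mu < 0\) the binomial coefficients in \eqref{eq:lagrange-1} have
both signs. The next proposition shows that the negative ones do not
contribute to the Fourier coefficient in \eqref{eq:Phi}. We write
\(n = (n_{1}, \dots, n_{N})\) for an ordered tuple of integers with
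\(|n_{i}| \geq 2\), and let
\begin{equation*}
  \ell(n) = \sum_{n_{i} < 0}|n_{i}|.
\end{equation*}
\begin{proposition}
  \label{prop:positivity}
  For \(c \in \Pset\) and \(k \geq 1\),
  \begin{equation}
    \label{eq:positivity}
    k\Phi_{k}(c) = \sum_{N \geq 1}\frac{1}{2^{N - 1}N}\sum_{n_{1} + \dots + n_{N} = k}
    \binom{\ell(n)}{N - 1}b^{\ell(n) - N + 1}c_{|n_{1}|}\cdots c_{|n_{N}|}.
  \end{equation}
  Every term in this sum is nonnegative.
\end{proposition}
\begin{proof}
  Let \(\mu = 1 - k / 2\). The function \((R^{2\mu} - 1) / \mu\)
  differs from \(b^{\mu}(Y^{\mu} - 1) / \mu\) by a constant, which does
  not affect \eqref{eq:Phi}. Insert \eqref{eq:lagrange-1} with
  \(\beta_{j} = \gamma_{j}\cos(j\theta)\) and integrate term by term.
  We have
  \begin{equation*}
    \frac{1}{\pi}\int_{0}^{2\pi}\cos(k\theta)\prod_{i = 1}^{N}\cos(j_{i}\theta)\ d\theta
    = \frac{1}{2^{N - 1}}\#\{n : |n_{i}| = j_{i},\ n_{1} + \dots + n_{N} = k\}.
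  \end{equation*}
  For each tuple counted here \(2J = \sum|n_{i}| = k + 2\ell(n)\), so
  that
  \begin{equation*}
    J + \mu - 1 = \ell(n).
  \end{equation*}
  This is a nonnegative integer, and hence the binomial coefficient is
  nonnegative. Finally,
  \(b^{\mu}\prod\gamma_{j_{i}} = b^{\mu + J - N}\prod c_{j_{i}}\) and
  \(\mu + J - N = \ell(n) - N + 1\).
\end{proof}
\begin{example}
  If \(c_{j} = 0\) for \(j \geq 3\), then \(D\) is an ellipse with
  semiaxes \(1\) and \(\lambda = \sqrt{(1 - c_{2}) / (1 + c_{2})}\). In
  \eqref{eq:positivity} we have \(\ell(n) = N - k / 2\), so
  \(\Phi_{k} = 0\) for \(k \neq 2\). For \(k = 2\) we get the
  generating function of the Catalan numbers,
  \begin{equation*}
    \Phi_{2} = \sum_{s \geq 0}\frac{1}{2s + 1}\binom{2s + 1}{s}\Big(\frac{c_{2}}{2}\Big)^{2s + 1}
    = \frac{1 - \sqrt{1 - c_{2}^{2}}}{c_{2}} = \frac{1 - \lambda}{1 + \lambda}.
  \end{equation*}
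  Proposition \ref{prop:reduction} then gives Kirchhoff's value
  \(\Omega = \lambda / (1 + \lambda)^{2}\). The excluded point
  \(c_{2} = 1\) corresponds to the collapse of the ellipse onto a
  segment.
\end{example}

\section{Bounds for \(\Phi\)}
\label{sec:bounds}
We first bound \(\Phi\) from above. The same argument shows that
\(\|\Phi(c)\|\) is continuous, although \(\|c\|\) is not continuous on
\(\Pset\). This will keep the stagnation point from being lost when we
pass to a limit.
\begin{lemma}
  \label{lemma:upper}
  The function \(c \mapsto \|\Phi(c)\|\) is continuous on \(\Pset\).
  It vanishes at \(c = 0\), and for \(c \neq 0\)
  \begin{equation*}
    \|\Phi(c)\| < 2\sum_{j \geq 2}c_{j} < 2.
  \end{equation*}
\end{lemma}
\begin{proof}
  Since \(D\) is star-shaped, \eqref{eq:interior} shows that
  \(\sum_{k \geq 1}\Phi_{k}z^{k}\) continues holomorphically to \(D\),
  which contains the segment \([0, 1)\). By Pringsheim's theorem, a
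  power series with nonnegative coefficients is singular at the point
  where its circle of convergence meets the positive real axis. The
  radius of convergence is therefore at least \(1\), and
  \eqref{eq:interior} holds on \([0, 1)\). Differentiating and letting
  \(x \to 1^{-}\), we get by monotone convergence
  \begin{equation}
    \label{eq:sum-rule}
    \Phi_{1} + \|\Phi\| = 2 - 4\partial_{x}\psi_{D}(1),\quad
    \partial_{x}\psi_{D}(1) = \frac{1}{2\pi}\int_{D}\real\frac{1}{1 - w}\ dw.
  \end{equation}
  The kernel is integrable on the unit disc and \(R\) depends
  continuously on \(c\), so \(\|\Phi\|\) is continuous.

  For \(x > 1\) we have
  \begin{equation*}
    2\pi\partial_{x}\psi_{D}(x) = \sum_{k \geq 0}\frac{M_{k}}{x^{k + 1}},\quad
    M_{k} = \frac{1}{k + 2}\int_{0}^{2\pi}R^{k + 2}\cos(k\theta)\ d\theta.
  \end{equation*}
  Writing \(R^{k + 2} = b^{k / 2 + 1}e^{(k / 2 + 1)Z}\), Lemma
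  \ref{lemma:convergence} shows that \(M_{0} \geq \pi b\), that all
  \(M_{k}\) are nonnegative, and that \(M_{k} > 0\) if \(c_{k} > 0\).
  Letting \(x \to 1^{+}\) gives \(\partial_{x}\psi_{D}(1) > b / 2\) for
  \(c \neq 0\). Since \(\Phi_{1} \geq 0\), \eqref{eq:sum-rule} now
  gives \(\|\Phi\| < 2(1 - b)\).
\end{proof}

Lower bounds are obtained by discarding terms in
\eqref{eq:positivity}. Let
\begin{equation*}
  \tau(c) = \sum_{N \geq 0}\frac{1}{2^{N}}\sum_{n_{1} + \dots + n_{N} = 0}
  \binom{\ell(n)}{N}b^{\ell(n) - N}c_{|n_{1}|}\cdots c_{|n_{N}|} \in [1, \infty],
\end{equation*}
where the term \(N = 0\) is \(1\). Let \(\tau_{k}(c)\) be the same sum
restricted to tuples with \(|n_{i}| \neq k\) for all \(i\).
\begin{lemma}
  \label{lemma:lower}
  Let \(c \in \Pset\) and \(c_{k} > 0\). Then
  \(k\Phi_{k} \geq c_{k}\tau_{k}(c)\) and \(k\Phi_{k} > c_{k}\). If
  \(k \geq 3\), then also
  \begin{equation}
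    \label{eq:no-collapse}
    k\Phi_{k} \geq \frac{c_{k}}{\sqrt{1 - c_{2}^{2}}}.
  \end{equation}
\end{lemma}
\begin{proof}
  Take a tuple of length \(N\) occurring in \(\tau_{k}\) and insert the
  entry \(k\) in any of the \(N + 1\) possible positions. This does not
  change \(\ell\), and it produces distinct tuples occurring in
  \eqref{eq:positivity}. Their total contribution is
  \(c_{k}\tau_{k}\).

  The second inequality follows by keeping only the tuples \((k)\) and
  \((k, k, -k)\). For the third we keep the tuples in \(\tau_{k}\) with
  all entries equal to \(\pm 2\). They have \(N = \ell = 2s\), and they
  contribute
  \(\sum_{s \geq 0}\binom{2s}{s}(c_{2} / 2)^{2s} = (1 - c_{2}^{2})^{-1 / 2}\).
\end{proof}
The last bound will be used to count the corners.
\begin{lemma}
  \label{lemma:lower-limit}
  Suppose that \(c^{(i)} \to c\) in \(\Pset\), with \(c^{(i)}_{k} > 0\)
  and \(c_{k} = 0\). Then
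  \begin{equation*}
    \liminf_{i \to \infty}\frac{k\Phi_{k}(c^{(i)})}{c^{(i)}_{k}}
    \geq \frac{1}{2\pi}\int_{0}^{2\pi}\frac{d\theta}{q_{R}(\theta)},
  \end{equation*}
  where \(q_{R}\) is the function associated with \(c\).
\end{lemma}
\begin{proof}
  By Lemma \ref{lemma:lower} and Fatou's lemma for sums, the left hand
  side is at least \(\tau_{k}(c)\). This equals \(\tau(c)\) because
  \(c_{k} = 0\).

  The series \(g'(Y) = \frac{1}{2}\sum j\beta_{j}e^{(j / 2 - 1)Z}\) has
  nonnegative coefficients and no constant term. By Lemma
  \ref{lemma:convergence} its value at \(\beta = \gamma\) is at most
  \(\|c\| / 2 \leq 1\). For \(0 < t < 1\) let \(q_{t}(\theta)\) be the
  value of \(1 - g'(Y)\) at \(\beta_{j} = t\gamma_{j}\cos(j\theta)\).
  Then \(q_{t} \geq 1 - t\), the series \eqref{eq:lagrange-2} for
  \(1 / q_{t}\) converges absolutely, and \(q_{t} \to q_{R}\) as
  \(t \to 1\).

  Average \eqref{eq:lagrange-2} over \(\theta\) as in the proof of
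  Proposition \ref{prop:positivity}. Only tuples with sum zero remain,
  and for them \(J = \ell(n)\). The mean of \(1 / q_{t}\) is thus the
  series for \(\tau(c)\) with the terms of length \(N\) multiplied by
  \(t^{N}\), so it is at most \(\tau(c)\). Fatou's lemma as \(t \to 1\)
  completes the proof.
\end{proof}

\section{Construction of the solutions}
\label{sec:construction}
Fix \(m \geq 1\), and let \(\Pset_{m}\) consist of those
\(c \in \Pset\) for which \(c_{j} = 0\) unless \(m\) divides \(j\). By
\eqref{eq:positivity}, if \(c \in \Pset_{m}\) then \(\Phi_{k} = 0\)
unless \(m\) divides \(k\). Let \(m_{2} = m_{1} + m\). Then \(m_{1}\)
and \(m_{2}\) are the two smallest admissible indices, and their
greatest common divisor is \(m\).

Problem \eqref{eq:fixed-point} also has solutions with more symmetry
than we want, and its right hand side is undefined at \(c = 0\). We
deal with both issues by adding a small positive term, a standard
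device in the theory of positive operators \cite{Krasnoselskii}. Let
\(e\) be the sequence with \(e_{j} = 1 / j\) for
\(j \in \{m_{1}, m_{2}\}\) and \(e_{j} = 0\) otherwise, so that
\(\|e\| = 2\). For \(0 < \epsilon < 1\) define
\begin{equation*}
  G_{\epsilon}(\kappa, c) = 2\kappa\frac{\Phi(c) + \epsilon e}{\|\Phi(c)\| + 2\epsilon},\quad
  X_{\epsilon} = \Big\{c \in \Pset_{m} : c_{2} \leq \frac{2 + \epsilon}{2 + 2\epsilon}\Big\}.
\end{equation*}

A continuum is a nonempty compact connected metric space. We use three
standard facts.
\begin{enumerate}
\item[(a)] If \(X\) is a nonempty compact convex subset of a Banach
  space and \(G : [0, 1] \times X \to X\) is continuous, then
  \(\{(\kappa, c) : G(\kappa, c) = c\}\) contains a continuum meeting
  both \(\kappa = 0\) and \(\kappa = 1\) \cite{Browder}.
\item[(b)] Every sequence of continua in a compact metric space has a
  subsequence that converges in the Hausdorff distance to a continuum
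  \cite[Chapter IV]{Nadler}.
\item[(c)] If \(U\) is a proper open subset of a continuum, then the
  closure of each component of \(U\) meets the complement of \(U\)
  \cite[Chapter V]{Nadler}.
\end{enumerate}
\begin{proposition}
  \label{prop:existence}
  There is a continuum \(\Sset \subset [0, 1] \times \Pset_{m}\)
  containing \((0, 0)\) and a point with \(\kappa = 1\), on which
  \(\|c\| = 2\kappa\). At each point of \(\Sset\) with \(\kappa > 0\)
  we have
  \begin{equation}
    \label{eq:a}
    \Phi(c) = ac,\quad a = \frac{\|\Phi(c)\|}{2\kappa},\quad
    \frac{1}{m_{1}} \leq a < \frac{2}{m_{1}},
  \end{equation}
  and if \(m \geq 2\) then \(c_{m} > 0\). Moreover, for each such point
  and each \(k \in \{m_{1}, m_{2}\}\),
  \begin{equation}
    \label{eq:alternative}
    c_{k} > 0 \quad\text{or}\quad \int_{0}^{2\pi}\frac{d\theta}{q_{R}(\theta)} < \infty.
  \end{equation}
\end{proposition}
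\begin{proof}
  By Proposition \ref{prop:positivity} the sequence
  \(G_{\epsilon}(\kappa, c)\) is nonnegative, and
  \(\|G_{\epsilon}(\kappa, c)\| = 2\kappa\). By Lemma \ref{lemma:upper}
  its entry of index \(2\) is at most
  \begin{equation*}
    \frac{\|\Phi\| + \epsilon}{\|\Phi\| + 2\epsilon} \leq \frac{2 + \epsilon}{2 + 2\epsilon}.
  \end{equation*}
  So \(G_{\epsilon}\) maps \([0, 1] \times X_{\epsilon}\) into
  \(X_{\epsilon}\). It is continuous because each \(\Phi_{k}\) and
  \(\|\Phi\|\) are continuous. By (a) there is a continuum
  \(\Sset_{\epsilon}\) of fixed points which contains \((0, 0)\) and a
  point with \(\kappa = 1\).

  Next we bound the fixed points uniformly in \(\epsilon\). At a point
  of \(\Sset_{\epsilon}\) with \(\kappa > 0\) we have
  \begin{equation}
    \label{eq:perturbed}
    a_{\epsilon}c = \Phi(c) + \epsilon e,\quad
    \kappa a_{\epsilon} = \frac{1}{2}\|\Phi(c)\| + \epsilon \leq 2.
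  \end{equation}
  In particular \(c_{m_{1}}\) and \(c_{m_{2}}\) are positive, and
  \(a_{\epsilon} \geq \Phi_{k} / c_{k}\) for these two indices. Lemma
  \ref{lemma:lower} with \(k = m_{1}\) gives
  \(a_{\epsilon} \geq 1 / m_{1}\). If \(m \geq 3\) then \(c_{2} = 0\).
  If \(m \leq 2\) then \(m_{2}\) is \(3\) or \(4\), and
  \eqref{eq:no-collapse} together with \(c_{2} \leq \kappa\) gives
  \begin{equation*}
    \frac{c_{2}}{\sqrt{1 - c_{2}^{2}}} \leq \kappa m_{2}a_{\epsilon} \leq 8.
  \end{equation*}
  Thus all \(\Sset_{\epsilon}\) lie in the compact set
  \([0, 1] \times \{c \in \Pset_{m} : c_{2} \leq 8 / \sqrt{65}\}\). By
  (b) they converge, along a sequence \(\epsilon \to 0\), to a
  continuum \(\Sset\) which contains \((0, 0)\) and a point with
  \(\kappa = 1\).

  Let \((\kappa, c) \in \Sset\) be the limit of
  \((\kappa_{\epsilon}, c^{\epsilon}) \in \Sset_{\epsilon}\). If
  \(\kappa = 0\), then \(\|c^{\epsilon}\| \to 0\) and \(c = 0\). If
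  \(\kappa > 0\), then the continuity of \(\|\Phi\|\) shows that
  \begin{equation*}
    a_{\epsilon} \to a = \frac{\|\Phi(c)\|}{2\kappa} \geq \frac{1}{m_{1}}.
  \end{equation*}
  Passing to the limit in each coordinate of \eqref{eq:perturbed} gives
  \(\Phi(c) = ac\), and therefore
  \(\|c\| = \|\Phi(c)\| / a = 2\kappa\).

  Let \(j_{0} \geq m_{1}\) be the smallest index with
  \(c_{j_{0}} > 0\). By Lemma \ref{lemma:upper},
  \begin{equation*}
    \kappa a < \sum_{j \geq 2}c_{j} \leq \frac{2\kappa}{j_{0}}.
  \end{equation*}
  This proves \(a < 2 / m_{1}\). Since \(a \geq 1 / m_{1}\), it also
  gives \(j_{0} < 2m_{1}\), which for \(m \geq 2\) means \(j_{0} = m\).
  Finally, if \(c_{k} = 0\) for some \(k \in \{m_{1}, m_{2}\}\), then
  Lemma \ref{lemma:lower-limit} applied to \(c^{\epsilon}\) bounds the
  mean of \(1 / q_{R}\) by \(ka\). This is \eqref{eq:alternative}.
\end{proof}

\section{Analysis of the corner}
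\label{sec:corner}
In this section \(c \in \Pset\) satisfies \(\|c\| = 2\) and
\(\Phi(c) = ac\) with \(0 < a < 1\). By Proposition
\ref{prop:reduction} both \(\Psi\) and \(\nabla\Psi\) vanish at
\(z = 1\), so we may subtract from the logarithmic kernel its first
order Taylor polynomial at this point. We then separate a harmonic
quadratic term from a bounded remainder, as is done for the unstable
obstacle problem in \cite{ASW}. The logarithmic form of the resulting
expansion goes back to \cite{Overman}.

Write \(z = 1 - \rho\xi\) with \(0 < \rho < 1 / 2\) and
\(\xi = e^{i\phi}\), \(|\phi| \leq \pi\). Let
\(D_{\rho} = (1 - D) / \rho\) and
\begin{equation*}
  K(\eta) = \log\Big|1 - \frac{1}{\eta}\Big|
  + \real\Big(\frac{1}{\eta} + \frac{\ind_{|\eta| > 1}}{2\eta^{2}}\Big),\quad
  \Lambda(\rho) = \frac{1}{2\pi}\int_{D_{\rho} \cap \{|\eta| > 1\}}\frac{d\eta}{\eta^{2}}.
\end{equation*}
The function \(K\) is integrable on \(\mathbb{C}\): it is
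\(\mathcal{O}(|\eta|^{-3})\) at infinity and has integrable
singularities at \(0\) and \(1\). Since \(D\) is symmetric about the
real axis and contained in the unit disc, \(\Lambda\) is real and
\begin{equation}
  \label{eq:Lambda}
  \Lambda(\rho) = \frac{1}{2\pi}\int_{\rho}^{2}\Theta(t)\frac{dt}{t},\quad
  \Theta(t) = \int_{\{\phi\, :\, 1 - te^{i\phi} \in D\}}\cos(2\phi)\ d\phi.
\end{equation}
\begin{lemma}
  \label{lemma:expansion}
  We have
  \begin{align}
    \label{eq:Psi-corner}
    \rho^{-2}\Psi(1 - \rho\xi)
    &= -\frac{1}{2}\Lambda(\rho)\cos(2\phi) - \frac{\Omega}{2}
      + \frac{1}{2\pi}\int_{\overline{\xi}D_{\rho}}K(\eta)\ d\eta,\\
    \label{eq:gradient-corner}
    \rho^{-1}(\Psi_{x} - i\Psi_{y})(1 - \rho\xi)
    &= \Lambda(\rho)\xi + \mathcal{O}(1),
  \end{align}
  where the last term on each line is bounded uniformly in \(\rho\) and
  \(\xi\).
\end{lemma}
\begin{proof}
  The function \(\Psi\) is unchanged if we subtract its first order
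  Taylor polynomial at \(1\). After this subtraction the quadratic term
  in \eqref{eq:vstate} becomes \(-\Omega\rho^{2} / 2\). With
  \(w = 1 - \rho\eta\), the potential \(\psi_{D}\) becomes
  \begin{equation*}
    \frac{\rho^{2}}{2\pi}\int_{D_{\rho}}\Big(\log\Big|1 - \frac{\xi}{\eta}\Big| + \real\frac{\xi}{\eta}\Big)\ d\eta.
  \end{equation*}
  The integrand equals
  \(K(\eta / \xi) - \frac{1}{2}\ind_{|\eta| > 1}\real(\xi^{2} / \eta^{2})\),
  which gives \eqref{eq:Psi-corner}. In the same way
  \begin{equation*}
    \rho^{-1}(\Psi_{x} - i\Psi_{y})(1 - \rho\xi)
    = \Omega\overline{\xi} + \frac{1}{2\pi}\int_{D_{\rho}}\Big(\frac{1}{\eta - \xi} - \frac{1}{\eta}\Big)\ d\eta.
  \end{equation*}
  This integrand differs from \(\ind_{|\eta| > 1}\xi / \eta^{2}\) by a
  function whose \(L^{1}(\mathbb{C})\) norm is finite and independent
  of \(\xi\).
\end{proof}
\begin{lemma}
  \label{lemma:Lambda}
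  \(\Lambda(\rho) \to \infty\) as \(\rho \to 0\).
\end{lemma}
\begin{proof}
  Taking \(\xi = 1\) in \eqref{eq:Psi-corner} and using
  \(\Psi = -\frac{a}{4}p\) gives
  \begin{equation}
    \label{eq:Lambda-p}
    \Lambda(\rho) = \frac{a}{2}\rho^{-2}p(1 - \rho, 0) + \mathcal{O}(1).
  \end{equation}
  Let \(\sigma = \sum j^{2}c_{j}\). Since \(\|c\| = 2\) and
  \(c_{2} < 1\), we have \(4 < \sigma \leq \infty\). Both \(p\) and
  \(p_{r}\) vanish at \((1, 0)\), and \(p_{rr}(r, 0)\) increases to
  \(\sigma - 4\) as \(r \to 1\). Hence
  \(\rho^{-2}p(1 - \rho, 0) \to (\sigma - 4) / 2\), and it is enough to
  show that \(\sigma = \infty\).

  Suppose that \(\sigma < \infty\). Then \(\Lambda\) is bounded, by
  \eqref{eq:Lambda-p}. Moreover \(p\) is \(C^{2}\) on the closed unit
  disc, and its value at a point \(1 - \rho e^{i\phi}\) of this disc is
  \begin{equation*}
    \frac{\rho^{2}}{2}\left((\sigma - 4)\cos^{2}\phi - \sigma\sin^{2}\phi + o(1)\right).
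  \end{equation*}
  Define \(\phi_{0} \in (0, \pi / 4)\) by
  \(\tan^{2}\phi_{0} = 1 - 4 / \sigma\). For fixed \(\phi\) and small
  \(\rho\), the point \(1 - \rho e^{i\phi}\) is in \(D\) if
  \(|\phi| < \phi_{0}\) and is not in \(D\) if \(|\phi| > \phi_{0}\).
  Thus \(\Theta(t) \to \sin(2\phi_{0}) > 0\) as \(t \to 0\). By
  \eqref{eq:Lambda} this makes \(\Lambda\) unbounded, a contradiction.
\end{proof}
\begin{proposition}
  \label{prop:corner}
  The function \(R\) satisfies \eqref{eq:asymptotics}, and
  \(R'(\theta) \to \mp 1\) as \(\theta \to 0^{\pm}\). Moreover
  \begin{equation}
    \label{eq:divergence}
    \int_{0}^{2\pi}\frac{d\theta}{q_{R}(\theta)} = \infty.
  \end{equation}
\end{proposition}
\begin{proof}
  At a point of \(\partial D\) we have \(\Psi = 0\) and
  \(|\phi| < \pi / 2\). By \eqref{eq:Psi-corner} and Lemma
  \ref{lemma:Lambda}, \(\cos(2\phi) \to 0\) along \(\partial D\), so
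  \(|\phi| \to \pi / 4\). For small \(\rho\) the circle
  \(|z - 1| = \rho\) therefore meets \(\partial D\) only near
  \(\phi = \pm\pi / 4\). It contains the point \(1 - \rho\), which is
  in \(D\), and the point \(1 + \rho\), which is not. It follows that
  \(\ind_{D_{\rho}}\) converges almost everywhere to the characteristic
  function of the wedge \(|\arg\eta| < \pi / 4\), and that
  \(\Theta(t) \to 1\). Hence
  \begin{equation}
    \label{eq:Lambda-log}
    \Lambda(\rho) = \frac{1 + o(1)}{2\pi}\log\frac{1}{\rho}.
  \end{equation}

  Consider the part of \(\partial D\) with \(\theta > 0\), on which
  \(\xi \to e^{-i\pi / 4}\). The other part is its mirror image. By
  \eqref{eq:gradient-corner} the direction of \(\nabla\Psi\) tends to
  \(e^{i\pi / 4}\), so \(R' = -\Psi_{\theta} / \Psi_{r} \to -1\).

  The sets \(\overline{\xi}D_{\rho}\) converge almost everywhere to the
  first quadrant, over which the integral of \(K\) is \(3\pi / 8\) by
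  Lemma \ref{lemma:integral}. Dominated convergence in
  \eqref{eq:Psi-corner} gives
  \begin{equation*}
    \Lambda(\rho)\cos(2\phi) \to \frac{3}{8} - \Omega
  \end{equation*}
  along \(\partial D\). We also have
  \(1 - R = \rho\cos\phi + \mathcal{O}(\rho^{2})\) and
  \(\theta = \rho|\sin\phi| + \mathcal{O}(\rho^{2})\), so that
  \begin{equation*}
    \frac{1 - R}{\theta} = |\cot\phi| + \mathcal{O}(\rho)
    = 1 + \cos(2\phi) + \mathcal{O}(\cos^{2}(2\phi) + \rho).
  \end{equation*}
  Since \(\rho / \theta \to \sqrt{2}\), this and \eqref{eq:Lambda-log}
  give \eqref{eq:asymptotics}.

  Finally, \eqref{eq:gradient-corner} and \eqref{eq:Lambda-log} show
  that
  \begin{equation*}
    q_{R}(\theta) = \frac{2\Psi_{r}}{aR} = \mathcal{O}\Big(\theta\log\frac{1}{\theta}\Big),
  \end{equation*}
  and \eqref{eq:divergence} follows.
\end{proof}

\section{Monotonicity of the profile}
\label{sec:monotonicity}
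Let \(m \geq 2\), and let \(\Sset^{0}\) be the component of
\(\Sset \cap \{\kappa < 1\}\) that contains \((0, 0)\). In \cite{HMW}
the monotonicity of the profile is propagated along the branch by the
maximum principle. We use a spectral version of that argument, which
needs less regularity.
\begin{proposition}
  \label{prop:monotone}
  At every point of \(\Sset^{0}\) with \(\kappa > 0\) the function
  \(R\) is \(C^{1}\) and \(R' < 0\) on \((0, \pi / m)\). Moreover
  \(a \to 1 / m\) as \(\kappa \to 0\) in \(\Sset^{0}\).
\end{proposition}
\begin{proof}
  Let \(\kappa > 0\). The centre of rotation is the origin because
  \(\Phi_{1} = 0\). Since \(q_{R} \geq 1 - \kappa > 0\), Proposition
  \ref{prop:reduction} gives \(\Psi_{r} > 0\) on \(\partial D\), and
  \(R\) is \(C^{1}\) by the implicit function theorem. Put
  \(v = -RR'\) and \(\zeta(\theta) = R(\theta)e^{i\theta}\).
  Differentiating \(\Psi(\zeta(\theta)) = 0\) gives
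  \(\frac{a}{2}q_{R}v = \partial_{\theta}\psi_{D}\).

  Rotating the argument of \(\psi_{D}\) by an angle \(\alpha\) has the
  same effect as replacing \(R\) by \(R(\cdot + \alpha)\). Hence
  \begin{equation*}
    \partial_{\theta}\psi_{D}(z) = -\frac{1}{2\pi}\int_{0}^{2\pi}\log|z - \zeta(\phi)|\,v(\phi)\ d\phi,
  \end{equation*}
  first for \(z \notin \partial D\) and then for all \(z\) by
  continuity. As \(v\) is odd and \(\frac{2\pi}{m}\)-periodic, we
  obtain
  \begin{equation}
    \label{eq:v}
    aq_{R}(\theta)v(\theta) = \int_{0}^{\pi / m}H(\theta, \phi)v(\phi)\ d\phi,\quad
    H(\theta, \phi) = \frac{1}{\pi}\log\left|
      \frac{\zeta(\theta)^{m} - \overline{\zeta(\phi)^{m}}}{\zeta(\theta)^{m} - \zeta(\phi)^{m}}
    \right|.
  \end{equation}
  For \(\theta, \phi \in (0, \pi / m)\) both \(m\)-th powers lie in the
  upper half-plane, so the symmetric kernel \(H\) is positive.

  For each point of \(\Sset^{0}\), including \((0, 0)\), let \(A\) be
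  the operator on \(L^{2}(0, \pi / m)\) with kernel
  \(H(\theta, \phi) / \sqrt{q_{R}(\theta)q_{R}(\phi)}\). We claim that
  it depends continuously on the point in the Hilbert-Schmidt norm. On
  \(\Sset\) the quantity \(\|c\| = 2\kappa\) is continuous, so
  \(c^{(i)} \to c\) implies \(\sum j|c^{(i)}_{j} - c_{j}| \to 0\). Thus
  \(R\) and \(q_{R}\) vary continuously in the uniform norm. They are
  locally bounded away from zero, and the kernels are locally dominated
  by a multiple of \(1 + |\log|\theta - \phi||\). The claim follows by
  dominated convergence.

  The two largest eigenvalues \(\lambda_{1}\) and \(\lambda_{2}\) of
  \(A\), defined by the min-max principle, are therefore continuous on
  \(\Sset^{0}\). Since the kernel is positive, the Perron-Frobenius
  theorem gives \(\lambda_{1} > \lambda_{2}\) and a positive
  eigenfunction for \(\lambda_{1}\). At \((0, 0)\) the kernel is
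  \(\frac{2}{\pi}\sum_{l \geq 1}\frac{1}{l}\sin(lm\theta)\sin(lm\phi)\),
  so there \(\lambda_{1} = 1 / m\) and \(\lambda_{2} = 1 / (2m)\).

  For \(\kappa > 0\) the function \(R\) is not constant, so
  \eqref{eq:v} shows that \(a\) is an eigenvalue of \(A\), with
  eigenfunction \(\sqrt{q_{R}}\,v\). As \(a \geq 1 / m\), we must have
  \(a = \lambda_{1}\) for small \(\kappa\), and hence
  \(a \to 1 / m\). Define \(a = 1 / m\) at \((0, 0)\), so that \(a\) is
  continuous on \(\Sset^{0}\).

  The disjoint closed sets \(\{a = \lambda_{1}\}\) and
  \(\{a \leq \lambda_{2}\}\) cover the connected set \(\Sset^{0}\), and
  the first is nonempty. So \(a = \lambda_{1}\) throughout, and \(v\)
  does not change sign on \((0, \pi / m)\). It is nonnegative because
  \(R\) is largest at \(0\), and \eqref{eq:v} then shows that it is
  positive.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:branch}}
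\label{sec:proof}
It remains to combine the previous sections.
\begin{proof}[Proof of Theorem \ref{thm:main}]
  Take any point \((1, c)\) of the continuum \(\Sset\) in Proposition
  \ref{prop:existence}. By \eqref{eq:a} we have \(\Phi(c) = ac\) with
  \(0 < a < 1\). Proposition \ref{prop:reduction} shows that \(D(c)\)
  satisfies \eqref{eq:vstate} with \(\Omega = (1 - a) / 2\) and a real
  centre \(z_{0}\), which is zero for \(m \geq 2\). The function \(R\)
  is even and \(\frac{2\pi}{m}\)-periodic because \(c \in \Pset_{m}\).

  Since \(\|c\| = 2\), Proposition \ref{prop:corner} applies. By
  \eqref{eq:divergence} and \eqref{eq:alternative}, both \(c_{m_{1}}\)
  and \(c_{m_{2}}\) are positive. These two indices have greatest
  common divisor \(m\), so Lemma \ref{lemma:domain} shows that \(R\) is
  less than \(1\) and real analytic on \((0, \frac{2\pi}{m})\).
  Together with Proposition \ref{prop:corner} this proves parts 1 and
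  2. In particular \(\partial D\) is piecewise \(C^{1}\).

  The Fourier coefficients of \(R = b^{1 / 2}e^{Z / 2}\) are
  nonnegative by Lemma \ref{lemma:convergence}. We have
  \(a < 2 / m_{1}\) by \eqref{eq:a}, and \(a > 1 / m_{1}\) by Lemma
  \ref{lemma:lower} with \(k = m_{1}\). This proves part 3.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:branch}]
  The closure of \(\Sset^{0}\) is a continuum. By fact (c) in Section
  \ref{sec:construction} it contains a point with \(\kappa = 1\), and
  its points with \(\kappa < 1\) belong to \(\Sset^{0}\). Let
  \(\mathcal{C}_{m}\) be its image under
  \begin{equation*}
    (\kappa, c) \mapsto \Big(\frac{1 - a}{2}, R\Big),
  \end{equation*}
  with \(a = 1 / m\) at \((0, 0)\). This map is continuous by Lemmas
  \ref{lemma:domain} and \ref{lemma:upper} and Proposition
  \ref{prop:monotone}, so \(\mathcal{C}_{m}\) is compact and connected.
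  By Proposition \ref{prop:reduction} its elements solve
  \eqref{eq:vstate}, and the parameter \(\kappa\) agrees with
  \eqref{eq:kappa}. Part 1 holds because \(\|c\| = 2\kappa\).

  For \(0 < \kappa < 1\) we have
  \(\Psi_{r} = \frac{a}{2}Rq_{R} > 0\) on \(\partial D\), and
  Proposition \ref{prop:monotone} gives the statements about \(R'\).
  Since \(c_{m} > 0\), part 3 of Theorem \ref{thm:main} follows exactly
  as in the previous proof. This proves part 2.

  The previous proof applies to every point of \(\Sset\) with
  \(\kappa = 1\). If such a point lies in the closure of \(\Sset^{0}\),
  then its profile is a uniform limit of functions that decrease on
  \([0, \pi / m]\). Being real analytic and nonconstant on
  \((0, 2\pi / m)\), it is strictly decreasing on \([0, \pi / m]\).
  This proves part 3.
\end{proof}

\appendix

\section{An integral over a quadrant}
\label{sec:integral}
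The following value was used in the proof of Proposition
\ref{prop:corner}.
\begin{lemma}
  \label{lemma:integral}
  The integral of \(K\) over the quadrant \(0 < \arg\eta < \pi / 2\)
  equals \(3\pi / 8\).
\end{lemma}
\begin{proof}
  For \(\eta = te^{i\phi}\) we have
  \begin{equation*}
    K(\eta) =
    \begin{cases}
      \displaystyle -\log t + \frac{\cos\phi}{t} - \sum_{n \geq 1}\frac{t^{n}\cos(n\phi)}{n}, & t < 1,\\[3mm]
      \displaystyle -\sum_{n \geq 3}\frac{\cos(n\phi)}{nt^{n}}, & t > 1.
    \end{cases}
  \end{equation*}
  Both series converge in \(L^{1}\), so we may integrate term by term
  against \(t\,dt\,d\phi\). The terms with even \(n\) integrate to
  zero, and we are left with
  \begin{equation*}
    \frac{\pi}{8} + 2\sum_{n \text{ odd}}\frac{\sin(n\pi / 2)}{n(4 - n^{2})}.
  \end{equation*}
  Using
  \begin{equation*}
    \frac{1}{n(4 - n^{2})} = \frac{1}{4n} - \frac{1}{8(n - 2)} - \frac{1}{8(n + 2)}
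  \end{equation*}
  and Leibniz's series, the sum equals
  \begin{equation*}
    \frac{\pi}{16} + \frac{1}{8}\Big(1 + \frac{\pi}{4}\Big) - \frac{1}{8}\Big(1 - \frac{\pi}{4}\Big) = \frac{\pi}{8}.
  \end{equation*}
  The integral is therefore \(\pi / 8 + \pi / 4 = 3\pi / 8\).
\end{proof}

\end{document}
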